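# Liouville–Green form without turning-point hypotheses, and linear differential equations in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $r\times r$ holomorphic matrix function bounded by $M$ on a disc. We prove that a smaller concentric disc can be covered by $(r\log M)^{O(1)}$ discs, on each of which $y'=Ay$ has an exact fundamental matrix $Ue^{\Phi}$ with $\Phi$ diagonal and $U,\Phi$ slowly varying. Nothing is assumed about turning points or about how $A$ depends on parameters. We deduce that linear systems with rational coefficients can be solved, with residual $2^{-p}$, in deterministic time polynomial in $p$ and the bit length of the system. The cost is thus polynomial in the dimension and in the logarithm of the frequency. In particular, Jacobi and Gegenbauer polynomials at any complex argument, their zeros and Gauss weights, and Sturm–Liouville eigenvalues can be computed in time polynomial in the precision and in the number of digits of the degree and of all parameters.

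## 1. Introduction

### 1.1 Background

A solution of

$$y'=A(z)y \tag{1}$$

with $\|A\|\approx M$ can oscillate about $M$ times on a unit interval. Uniform asymptotics aims to describe such solutions by slowly varying functions, with guaranteed errors, at a cost that hardly grows with $M$.

The classical theory [12, 17] does this one configuration of turning points and poles at a time. Dunster [5] treats a simple pole. He obtains computable expansions with error bounds for the Gegenbauer polynomials $C_n^{(\lambda)}(z)$, with $n$ large and $\lambda$ bounded. A turning point coalescing with a pole requires a separate theory [4, 6]. Exact Liouville–Green (LG) solutions of second-order equations are known by Borel summation in suitable domains that avoid turning points [11]. Lozier and Olver [10, §7] observed that "enormous gaps remain for functions having variable parameters in addition to the argument", especially for complex variables.

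On the computational side, the closest results are these.

- Bremer and Rokhlin [3] prove the existence of slowly varying phase functions for second-order equations without turning points.
- Bremer [2], Aubry and Bremer [1], and Hu and Bremer [7] give solvers whose cost is observed to be independent of frequency. They work where the eigenvalues of $A$ are distinct, and split the interval at isolated turning points.
- A fixed holonomic function can be evaluated in time quasi-linear in the precision [16]. This does not control the dependence on large parameters.
- Johansson and Mezzarobba [9] treat Legendre polynomials rigorously at any degree and precision. Johansson [8] gives rigorous enclosures for general hypergeometric functions, by series whose length grows with the parameters.

To my knowledge, no bound polylogarithmic in $M$ has been proved that holds uniformly over arbitrary configurations of turning points.

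### 1.2 Results

Throughout, $r\ge2$ is the size of $A$. The letters $C,c$ denote effective positive absolute constants that may change from line to line. Vector norms are Euclidean and $\|\cdot\|$ is the operator norm. The transfer matrix of (1) from $\tau$ to $t$ is $T(t,\tau)$.

**Definition.** An open disc is an *LG disc with bound $K$* if (1) has a fundamental matrix $Ue^{\Phi}$ on it, where $U$ and $\Phi$ are holomorphic, $\Phi$ is diagonal, and $\|U\|,\|U^{-1}\|,\|\Phi\|\le K$.

The *half* of a disc is the concentric disc of half the radius. On the half of an LG disc, $U$ and $\Phi$ are within $2^{-p}$ of polynomials of degree $O(p+\log K)$. This is the sense in which they vary slowly.

**Theorem 1.**

(a) *Let $A$ be holomorphic in $|z|<4$, with $\|A\|\le M$ and $M\ge4$. Put $\mathcal L=r\log(rM)$. Then $|z|\le1$ is covered by the halves of at most $\mathcal L^{C}$ LG discs with bound $\exp(C\mathcal L^2)$.*

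(b) *Let $A=B/q$, where the matrix $B$ and the scalar $q$ are polynomials of degree at most $d$, with $d\ge1$. There is a set $\Sigma$ of at most $4dr^8$ points, containing the zeros of $q$, with the following property. If $D(z_0,\rho)$ misses $\Sigma$ and $\|A\|\le M$ on $D(z_0,\rho/2)$, then $D(z_0,(rd)^{-C}\rho)$ is an LG disc with bound $\big(rd(1+\rho M)\big)^{Cr^2}$.*

For polynomial $A$ with $r$ and $d$ fixed, part (b) and Lemma 5 give a cover by $O(\log M)$ discs with bound $M^{O(1)}$. Airy's equation shows that this number is optimal (§4.3).

In the next two theorems, polynomials are given by full lists of coefficients, and integers and rationals are written in binary. The total input length is $s$. *Polynomial time* means $(s+p)^{O(1)}$ deterministic bit operations. Coefficients can therefore be exponentially large compared with the running time.

**Theorem 2.** *Let $A=B/q$ have coefficients in $\mathbb Q(i)$, with $q\neq0$ on $[0,1]$. In polynomial time one can compute a partition of $[0,1]$ into intervals $J$, and polynomial matrices $U_J,\Phi_J$ over $\mathbb Q(i)$ with $\Phi_J$ diagonal, such that $Y_J=U_Je^{\Phi_J}$ is invertible on $J$ and*

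$$\|Y_J'Y_J^{-1}-A\|\le2^{-p}\quad\text{on }J .$$

The dimension is part of the input, and $A(t)$ need not be diagonalizable anywhere.

Theorem 2 bounds the residual. Section 6 converts this into a bound on the true error along progressive paths, which gives the next theorem. Values are returned in floating point, with the exponent in binary.

**Theorem 3.** *The following can be computed in polynomial time.*

(i) *For $n\ge1$, rational $\alpha,\beta>-1$ and $z\in\mathbb Q(i)$: the values $P(z)$ and $P'(z)$ of $P=P_n^{(\alpha,\beta)}$, with error at most $2^{-p}(|P(z)|+|P'(z)|)$. For $z\notin[-1,1]$, also $P(z)$ with relative error $2^{-p}$.*

(ii) *The $k$-th zero of $P_n^{(\alpha,\beta)}$ with error $2^{-p}$, and its Gauss–Jacobi weight with relative error $2^{-p}$.*

(iii) *The $k$-th Dirichlet eigenvalue of $-y''+Vy$ on $[0,1]$, with error $2^{-p}$, for any $V\in\mathbb Q(x)$ without poles there.*

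(iv) *The matrix $T(1,0)$ with error $2^{-p}$, for $A$ as in Theorem 2 with $A+A^*\le0$. This includes time-dependent Schrödinger equations, with no gap condition.*

Here $n$ and $k$ are also written in binary. Gegenbauer polynomials are the case $\alpha=\beta=\lambda-\frac12$, up to a ratio of gamma functions. No relation between $n$, $\lambda$ and $z$ is needed.

The exponents in these bounds are large, and I make no claim of practical speed. I also do not claim relative accuracy for ${}_2F_1$ with arbitrary complex parameters.

### 1.3 Method

We study the linear equation

$$X'=[A,X] \tag{2}$$

for Lewis–Riesenfeld invariants [14]. For second-order equations it amounts to Appell's equation, which is used numerically in [15].

The main analytic step, proved by Levi's parametrix method, is that a solution of (2) bounded at two suitable points is bounded on a disc between them. The singular value decomposition of the transfer matrix supplies $r$ projectors that solve (2) and have norm one at both points. These projectors give the LG form.

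The algorithm finds a slowly varying approximate solution of (2) by linear algebra, in the spirit of Levin's method [13]. It then separates the eigenvalues by a greedy search.

## 2. Preliminaries

We use the following standard computational facts.

- Exact linear algebra over $\mathbb Q(i)$ and $\mathbb Q(i)[z]$, approximation of polynomial zeros, and evaluation of $\exp$, $\log$ and real $\log\Gamma$ take polynomial time.
- Distinct zeros of a polynomial of bit length $s$ are at least $2^{-s^{O(1)}}$ apart.
- Suppose $f$ is holomorphic and bounded by $K$ on a disc, and can be evaluated in polynomial time. The discretized Cauchy formula then gives a polynomial approximating $f$ and its derivative on the half disc, in time polynomial also in $\log K$.

**Lemma 4.** *Let $\Delta\ge1$.*

(i) *If a polynomial $f$ of degree at most $\Delta$ has no zero in $|z|<R$, then $|f^{(l)}/f|\le(2\Delta/R)^l$ for $|z|\le R/2$.*

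(ii) *Let $\mu$ be holomorphic and zero-free in $|z|<R$. Suppose $P(z,\mu(z))=0$, where $P(z,\zeta)$ is a nonzero polynomial of degree at most $\Delta$ in $z$. Then $|\mu'/\mu|\le C\Delta/R$ for $|z|\le R/2$.*

*Proof.* For (i), differentiate the factorization of $f$.

For (ii), assume $\mu$ is not constant, and remove from $P$ all factors $\zeta-\zeta_0$. Then $P(\cdot,\zeta_0)\not\equiv0$ for every $\zeta_0$, so $\mu$ takes each value at most $\Delta$ times. Hence the image of $\log\mu$ contains no disc of radius greater than $\pi\Delta$. By Bloch's theorem it contains a disc of radius $cR|\mu'(z)/\mu(z)|$ whenever $|z|\le R/2$. ∎

**Lemma 5.** *Let $S\subset\mathbb C$ be finite and $0<\theta,\delta\le\frac12$. An interval or square of side at most $2$ has a dyadic partition into at most $C(|S|+1)\theta^{-2}\log(1/\delta)$ pieces, where a piece with centre $z_0$ has diameter at most*

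$$\max\big\{\delta,\ \theta\min(1,\operatorname{dist}(z_0,S))\big\}.$$

*Proof.* Subdivide every piece that violates the bound. If such a piece has diameter $\ell$, then $\ell>\delta$, and either $\ell>\theta$ or its centre is within $\ell/\theta$ of $S$. Each generation has at most $C(|S|+1)\theta^{-2}$ such pieces. ∎

When $S$ is the zero set of given polynomials, such a partition can be computed by approximating $S$ within $\delta$ and replacing $\theta$ by $\theta/2$.

## 3. A two-point inequality

The constants in the next proposition do not depend on the size of the coefficients.

**Proposition 6.** *Let $\mathcal F$ be a family of $n$ operators $Ly=\sum_k(b_ky)^{(k)}$. Suppose each has order between $1$ and $m$, and polynomial coefficients of degree at most $\Delta$, where $\Delta\ge1$. Put $\mathcal N=2nm\Delta$. There is a set $\Sigma$ of at most $3nm\Delta$ points, containing the zeros of every nonzero $b_k$, with the following property.*

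*If $D(z_0,\rho)$ misses $\Sigma$, there are points $z_\pm\in D(z_0,\rho/4)$ and a weight $w:D(z_0,\rho/4)\to[0,1]$, with $w\ge\frac12$ on $D(z_0,\mathcal N^{-C}\rho)$, such that $[f]:=\sup w|f|$ satisfies*

$$[y]\le\mathcal N^{Cm}\left(\max_{j<m,\ \pm}\rho^j|y^{(j)}(z_\pm)|+\frac{[Ly]}{\max_{k\ge1}\rho^{-k}|b_k(z_0)|}\right) \tag{3}$$

*for every $L\in\mathcal F$ and every $y$ holomorphic in $D(z_0,\rho/2)$.*

*Proof.* **The exceptional set.** For each $L$ put $P(z,\zeta)=\sum_kb_k(z)\zeta^k$. Put into $\Sigma$ the zeros of each nonzero $b_k$. Add the zeros of one nonzero minor, of largest possible size, of the Sylvester matrix of $P$ and $\partial_\zeta P$. This gives at most $(m+1)\Delta+(2m-1)\Delta=3m\Delta$ points per operator.

Off $\Sigma$, the degree of $P(z,\cdot)$ and its number of distinct roots are constant. So on $D(z_0,\rho)$ the roots $\mu(z)$ are holomorphic, and each is zero-free or identically zero. The whole family has at most $nm$ roots.

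**The contours.** The statement is invariant under affine changes of $z$. Take $z_0=0$ and $\rho=1$, and put $\gamma=1/(20nm)$.

Rotating $z$ rotates all the roots. By pigeonhole we may assume that every nonzero $\mu(0)$ makes an angle at least $10\gamma$ with the imaginary axis. Likewise there is $R\in[1,e]$ with $\big|\log|\mu(0)/R|\big|\ge10\gamma$ for all of them. By Lemma 4(ii),

$$|\log(\mu(z)/\mu(0))|\le\gamma\qquad\text{for }|z|<\eta:=c\gamma/\Delta .$$

Let $\Gamma_\pm$ consist of the arc $|\zeta|=R$, $|\arg\zeta|\le\frac\pi2\pm2\gamma$, together with the radial rays from its endpoints to infinity. Orient both contours upwards. For $|z|<\eta$, no root lies on or between them, and $|\zeta-\mu(z)|\ge c\gamma(|\zeta|+|\mu(z)|)$ on $\Gamma_\pm$.

Fix $L$, and from now on let $m$ be its order. Factoring $P$ gives

$$|b_k(z)\zeta^k|\le(C/\gamma)^m|P(z,\zeta)|\qquad(|z|<\eta,\ \zeta\in\Gamma_\pm). \tag{4}$$

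Suppose $0<|x|\le1$ and $|\arg(\pm x)|\le\gamma$. Then $\operatorname{Re}\zeta x\le-|\zeta x|\sin\gamma$ on the rays of $\Gamma_\pm$, so

$$\int_{\Gamma_\pm}|e^{\zeta x}|\,|d\zeta|\le\frac C{\gamma|x|},\qquad\int_{\Gamma_\pm}|e^{\zeta x}|\frac{|d\zeta|}{|\zeta|}\le\frac C{(\gamma|x|)^{1/4}} . \tag{5}$$

Put $h=c_1\gamma\eta/\Delta$, with $c_1$ a small constant. Let $z_\pm=\pm h$, and let $\Omega$ be the rhombus $|\arg(h\pm z)|\le\gamma$. Define

$$w(z)=(1-|\operatorname{Re}z|/h)^{1/4}\ \text{ on }\Omega,\qquad w=0\ \text{ elsewhere}.$$

Then $w\ge\frac12$ on $D(0,h\sin\gamma)$. By Lemma 4(i), each nonzero $|b_k|$ varies by at most a factor $2$ on $\Omega$.

**A representation formula.** Fix $z\in\Omega\setminus\{\pm h\}$, and set

$$G_\pm(t)=\frac1{2\pi i}\int_{\Gamma_\pm}\frac{e^{\zeta(z-t)}}{P(z,\zeta)}\,d\zeta .$$

We use $G_+$ on the segment $[-h,z)$ and $G_-$ on $(z,h]$, so that (5) applies with $x=z-t$.

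The function $G_+$ is the sum of the residues to the left of the contours, and $-G_-$ is the sum of those to the right. Both therefore extend to entire functions of $t$. Moreover $(-\partial_t)^j(G_+-G_-)$ at $t=z$ equals $0$ for $j<m-1$, and equals $1/b_m(z)$ for $j=m-1$.

Define

$$\mathcal K_\pm=\sum_kb_k\,(-\partial_t)^kG_\pm,\qquad\mathcal B_\pm=\sum_{0\le j<k\le m}(b_ky)^{(j)}\,(-\partial_t)^{k-1-j}G_\pm .$$

Then $\mathcal B_\pm'=G_\pm Ly-\mathcal K_\pm y$ and $\mathcal B_+(z)-\mathcal B_-(z)=y(z)$. Integration along the broken line from $-h$ through $z$ to $h$ gives

$$y(z)=\mathcal B_+(-h)-\mathcal B_-(h)+\int(G_\pm Ly-\mathcal K_\pm y)\,dt. \tag{6}$$

On this line $|dt|\le2\,d(\operatorname{Re}t)$. Hence $\int w^{-1}|dt|\le\int w^{-2}|dt|\le Ch$.

**Estimates.** Since $\int_{\Gamma_\pm}e^{\zeta(z-t)}d\zeta=0$,

$$\mathcal K_\pm(t)=\frac1{2\pi i}\int_{\Gamma_\pm}e^{\zeta(z-t)}\left(\frac{P(t,\zeta)}{P(z,\zeta)}-1\right)d\zeta .$$

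For $\zeta\in\Gamma_\pm$, the polynomial $P(\cdot,\zeta)$ has no zero in $D(0,\eta)$. By Lemma 4(i), the bracket has modulus at most $C\Delta|z-t|/\eta$. Then (5) gives $|\mathcal K_\pm|\le C\Delta/(\gamma\eta)$. For small $c_1$ it follows that

$$\int|\mathcal K_\pm y|\,|dt|\le\tfrac12[y].$$

Let $E$ be the first maximum in (3). Lemma 4(i) gives $|(b_ky)^{(j)}(\pm h)|\le2(1+2\Delta)^j|b_k(z)|E$. Also $|z\pm h|\ge hw(z)^4$, and $|\zeta|\ge1$ on $\Gamma_\pm$. So (4) and (5) give

$$|\mathcal B_+(-h)|+|\mathcal B_-(h)|\le\mathcal N^{Cm}E/w(z).$$

For $k\ge1$, the same two estimates give $|b_k(0)G_\pm(t)|\le\mathcal N^{Cm}|z-t|^{-1/4}$. By Cauchy–Schwarz,

$$|b_k(0)|\int|G_\pm Ly|\,|dt|\le\mathcal N^{Cm}[Ly].$$

Multiply (6) by $w(z)$, take the supremum, and absorb the term $\frac12[y]$. This proves (3). ∎

## 4. Proof of Theorem 1

Let $Y$ be a fundamental matrix with columns $y_j$, and let $\tilde y_j$ be the rows of $Y^{-1}$. The matrices $\Pi_j=y_j\tilde y_j$ are complementary rank-one projectors, and each solves (2). We call them *the projectors of $Y$*.

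### 4.1 Bounded projectors give the LG form

**Lemma 7.** *Let $A$ be holomorphic near $\overline{D(z_0,\varrho)}$, and suppose $\varrho\|A\|\le K$ and $\|\Pi_j\|\le K$ there for all $j$. Then $D(z_0,\varrho/2)$ is an LG disc with bound $(rK)^C$.*

*Proof.* Rescale to the unit disc and fix $j$. Since $\operatorname{tr}\Pi_j=1$, some diagonal entry $f=y_{j,\nu}\tilde y_{j,\nu}$ has $|f(0)|\ge1/r$.

Let $B_1$ and $B_2$ be the finite Blaschke products formed from the zeros of $y_{j,\nu}$ and $\tilde y_{j,\nu}$ respectively. Then $g=f/(B_1B_2)$ is zero-free, with $|g|\le K$ and $|g(0)|\ge1/r$. Harnack's inequality for $\log(K/|g|)$ gives $|g|\ge K(rK)^{-3}$ on $|z|\le\frac12$.

Write $\tilde y_{j,\nu}=B_2e^{-\phi_j}$, and put

$$u_j=y_je^{-\phi_j}=\frac{\Pi_je_\nu}{B_2},\qquad v_j=e^{\phi_j}\tilde y_j=\frac{e_\nu^{\mathsf T}\Pi_j}{B_1g}.$$

These are holomorphic. The maximum principle gives $|u_j|\le K$ and $|gv_j|\le K$.

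The matrix $U$ with columns $u_j$ has inverse with rows $v_j$, and $Y=U\exp(\operatorname{diag}\phi_j)$. Finally, $\phi_j'=v_j(Au_j-u_j')$ is at most $(rK)^C$ in modulus on $|z|\le\frac12$. Subtracting the constants $\phi_j(0)$ finishes the proof. ∎

### 4.2 Construction of bounded projectors

Suppose $\|A\|\le M$ on $D(z_0,\rho/2)$, and let $z_\pm\in D(z_0,\rho/4)$ be any two points. Choose $Y$ so that the columns of $Y(z_-)$ are orthonormal right singular vectors of $T(z_+,z_-)$. The columns of $Y$ are then orthogonal at both points. Hence

$$\|\Pi_j(z_-)\|=\|\Pi_j(z_+)\|=1 .$$

Gronwall's inequality for (2), and Cauchy's estimate on discs of radius $\rho/(4+2\rho M)$, give

$$\rho^k\|\Pi_j^{(k)}(z_\pm)\|\le e\,k!\,(4+2\rho M)^k. \tag{7}$$

It remains to find scalar operators for the entries of $\Pi_j$, and to take $z_\pm$ from Proposition 6. Write a solution $X$ of (2) as a vector $x\in\mathbb C^n$, where $n=r^2$.

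**Part (b).** Here $x'=q^{-1}\widehat Bx$ with $\deg\widehat B\le d$. An entry $y=a_0x$ satisfies $y^{(k)}=q^{-k}a_kx$, where the row vectors $a_k$ are given by

$$a_{k+1}=qa_k'-kq'a_k+a_k\widehat B,\qquad\deg a_k\le kd .$$

Let $m'\le n$ be least such that $a_0,\dots,a_{m'}$ are dependent over $\mathbb C(z)$. Cramer's rule gives a relation $\sum c_ka_k=0$ with

$$\deg(c_kq^k)\le d(1+\dots+m')\le dr^4 .$$

So this entry of every solution of (2) satisfies $\sum c_kq^ky^{(k)}=0$. By Leibniz's rule the equation can be rewritten as $\sum(b_ky)^{(k)}=0$ without raising degrees.

Apply Proposition 6 to these $n$ operators, with $m=r^2$ and $\Delta=dr^4$, and add the zeros of $q$ to $\Sigma$. By (3) and (7),

$$\|\Pi_j\|\le\big(rd(1+\rho M)\big)^{Cr^2}\quad\text{on }D(z_0,(rd)^{-C}\rho). \tag{8}$$

Lemma 7 now proves (b).

**Part (a).** We replace the exact scalar equations by Hermite–Padé approximate ones. Put $\ell=\lceil C_1\log(rM)\rceil$, with $C_1$ a large constant, and let $m=\Delta=n\ell$.

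Fix an entry $y$ of $x$. For polynomials $b_1,\dots,b_m$ of degree at most $m$, every solution of (2) satisfies

$$Ly:=\sum_{k=1}^m(b_ky)^{(k)}=a(z)x,$$

where the holomorphic row vector $a$ depends linearly on the $b_k$.

There are $m(m+1)$ unknown coefficients. Requiring $a(z)=O(z^{m\ell})$ imposes $nm\ell=m^2$ linear conditions. So there is a solution whose largest coefficient has modulus $1$.

Gronwall's inequality and Cauchy's estimate, on discs of radius $1/(2M)$, give $|a|\le(CmM)^m$ for $|z|\le3$. By the Schwarz lemma,

$$|a(z)|\le(CmM)^m(2/3)^{m\ell}\qquad(|z|\le2).$$

Apply Proposition 6 to these $n$ operators. Here $\mathcal N\le\mathcal L^C$. Suppose that $|z_0|\le\frac32$, that $1/M\le\rho\le1$, and that $D(z_0,\rho)$ misses $\Sigma$.

In each operator some $b_k$ has Mahler measure at least $2^{-m}$. Each of its zeros $\xi$ satisfies $|z_0-\xi|\ge\frac\rho3\max(1,|\xi|)$. Hence $|b_k(z_0)|\ge(6M)^{-m}$.

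Let $x$ be the vector of entries of $\Pi_j$. Then $[x]$ is at most $r$ times the largest $[y]$ among its entries. By (3) and (7),

$$[x]\le r\mathcal N^{Cm}(CmM)^m\Big(1+(6M)^m(2/3)^{m\ell}[x]\Big).$$

The constants $C$ in this inequality do not depend on $C_1$, and $\mathcal N=2r^6\ell^2$. For large $C_1$, the coefficient of $[x]$ on the right is therefore at most $\frac12$. It follows that $\|\Pi_j\|\le\exp(C\mathcal L^2)$ on $D(z_0,\mathcal L^{-C}\rho)$, and Lemma 7 applies.

Finally, apply Lemma 5 to $[-1,1]^2$, with $S=\Sigma$, $\delta=1/(2M)$ and a sufficiently small $\theta=\mathcal L^{-C}$. Each piece of diameter greater than $\delta$ lies in the half of one of the LG discs just constructed. Each remaining piece lies in the half of a disc $D(z_0,1/M)$. That disc is an LG disc with bound $e$, by taking $U=T(z,z_0)$ and $\Phi=0$. ∎

### 4.3 Logarithmically many discs are necessary

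Take $A=M\begin{pmatrix}0&1\\z&0\end{pmatrix}$ and $\xi=M^{2/3}z$. For any fundamental matrix, $|(\Pi_1)_{12}|\ge|f_1f_2|$, where $f_1,f_2$ solve $f''(\xi)=\xi f(\xi)$ with initial data of norm one.

The coefficients of exponential growth on the three rays $\arg\xi=0,\pm2\pi/3$ are pairwise independent linear forms in the initial data. For each $f_i$, at least two of them have modulus at least $c$. So on some ray, $|f_1f_2|\ge c\exp|\xi|^{3/2}$ for $|\xi|\ge C$.

Consequently an LG disc with bound $K$ contains no disc about $0$ of radius greater than $\varrho_0=C(M^{-1}\log2K)^{2/3}$. If its half contains $x\ge0$, its radius is at most $2x+2\varrho_0$. When $\log K=O(\log^2M)$, covering $[0,1]$ therefore takes at least $c\log M$ discs for large $M$.

## 5. Proof of Theorem 2

Write $\nabla X=X'-[A,X]$. This operator is a derivation on matrix functions.

**Step 1. Localization.** By root separation, the zeros of $q$ are at distance at least $2^{-s^{O(1)}}$ from $[0,1]$. So in (8), for $z_0\in[0,1]$ and $\rho\le1$, we can take $M=2^{s^{O(1)}}$. The polynomials that define $\Sigma$ are obtained by linear algebra over $\mathbb Q(i)[z]$.

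Apply Lemma 5 with $\theta=(rd)^{-C}$ and $\delta=2^{-s^{O(1)}}$. On pieces of length greater than $\delta$ use (8), and on the others use Gronwall's inequality. Rescale each of the polynomially many pieces to $I=[-\frac1{16},\frac1{16}]$.

We are reduced to the following situation. On $|z|\le4$, the matrix $A$ and the projectors $\Pi_j$ of some fundamental matrix are holomorphic and bounded by a known number $K=2^{s^{O(1)}}$. The projectors themselves are not known. We enlarge $K$ so that $K\ge r$, and so that undoing the rescaling multiplies residuals by at most $K$.

Let $N$ be an integer parameter. Below, $H$ denotes a number of the form $(KN)^{r^C}$, where $C$ may grow from one occurrence to the next. We take $N=(s+p)^{O(1)}$ so large that every occurrence satisfies $H2^{-N}\le2^{-p}$.

**Step 2. Approximate solutions of (2).** Compute a polynomial $A_N$ of degree at most $N$ with $\|A-A_N\|\le K2^{-N}$ on $|z|\le1$. On matrix polynomials of degree at most $N$, define the positive definite Hermitian form

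$$Q(X)=|X|_2^2+4^N\,\big|X'-[A_N,X]\big|_2^2 ,$$

where $|\cdot|_2$ is the Euclidean norm of the list of coefficients. Exact Gram–Schmidt orthogonalization and rational scaling give a $Q$-orthogonal basis $(E_i)$ with $1\le Q(E_i)\le4$.

The degree-$N$ Taylor polynomial of $\Pi_j$ has $Q\le H$, by Cauchy's estimates. Therefore

$$\Pi_j(0)=\sum_ic_{ji}E_i(0)\quad\text{with }|c_{ji}|\le H. \tag{9}$$

**Step 3. A greedy search.** Let $\mathcal D(X)$ be the discriminant of the characteristic polynomial of $X(0)$. It has degree $D=r(r-1)$ in $X$.

Start from the constant matrix $X=2^{-N}\operatorname{diag}(1,\dots,r)$. As long as there are $i\le i'$ and $t\in\{1,\dots,D\}$ with

$$|\mathcal D(X+t(E_i+E_{i'}))|\ge2|\mathcal D(X)|,$$

replace $X$ by $X+t(E_i+E_{i'})$.

After $k$ steps, $Q(X)^{1/2}\le H+4Dk$ and

$$2^{k-ND}\le|\mathcal D(X)|\le(H+8Dk)^D .$$

So the search stops after $O(D(N+\log H))$ steps. The final $X$ has $Q(X)\le H$. Hence

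$$\|X\|\le H,\qquad\|\nabla X\|\le H2^{-N}\qquad(|z|\le\tfrac12). \tag{10}$$

**Step 4. The eigenvalues of $X(0)$ are at least $1/H$ apart.** They are distinct, since $\mathcal D(X)\neq0$. For a matrix $Z$, let $\lambda_a(t)$ be the eigenvalues of $X(0)+tZ$. Write $\lambda_a=\lambda_a(0)$, and let dots denote derivatives at $t=0$.

First take $Z=E_i(0)+E_{i'}(0)$. By the stopping rule and Lagrange interpolation, the discriminant of $X(0)+tZ$ has all its coefficients bounded by $H|\mathcal D(X)|$. So it has no zero in a disc $|t|<1/H$.

In that disc the differences $\lambda_a(t)-\lambda_b(t)$ are holomorphic and zero-free. They are roots of $\prod_{a\ne b}(\zeta-\lambda_a(t)+\lambda_b(t))$, which has degree at most $D$ in $t$. Lemma 4(ii) and Cauchy's estimate give

$$|\dot\lambda_a-\dot\lambda_b|+|\ddot\lambda_a-\ddot\lambda_b|\le H|\lambda_a-\lambda_b| . \tag{11}$$

Now $\dot\lambda_a$ is a linear form in $Z$ and $\ddot\lambda_a$ is a quadratic form. By polarization and (9), the estimate (11) also holds for $Z=\Pi_j(0)$.

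Let $\epsilon=|\lambda_1-\lambda_2|$ be the least gap, and let $\pi_a$ be the spectral projectors of $X(0)$. For $Z=\Pi_j(0)$ we have $\dot\lambda_a=\operatorname{tr}(\pi_a\Pi_j(0))$. Since $\sum_j\Pi_j=I_r$, we can choose $j$ with $|\dot\lambda_1|\ge1/r$. Since $\sum_a\dot\lambda_a=1$, (11) gives $|\dot\lambda_a|\le H$ for all $a$.

Because $Z$ has rank one, $\operatorname{tr}(\pi_aZ\pi_bZ)=\dot\lambda_a\dot\lambda_b$. Second-order perturbation theory and (11) then give

$$\ddot\lambda_a=2\sum_{b\neq a}\frac{\dot\lambda_a\dot\lambda_b}{\lambda_a-\lambda_b}=2\dot\lambda_a^2S_a+O(H),\qquad S_a:=\sum_{b\ne a}\frac1{\lambda_a-\lambda_b}. \tag{12}$$

By pigeonhole there is $\varrho\in[\epsilon,(9r)^r\epsilon]$ such that no eigenvalue satisfies $\varrho<|\lambda-\lambda_1|\le9r\varrho$. Let $\mathcal C=\{a:|\lambda_a-\lambda_1|\le\varrho\}$, and let $\bar\lambda$ be the mean of the $\lambda_a$ over $\mathcal C$.

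For $a\in\mathcal C$ we have $|\dot\lambda_a^2-\dot\lambda_1^2|\,|S_a|\le H\varrho\cdot r/\epsilon\le H$. So (11), (12) and $|\dot\lambda_1|\ge1/r$ give $|S_a-S_1|\le H$. Therefore

$$\Big|\sum_{a\in\mathcal C}(\lambda_a-\bar\lambda)S_a\Big|=\Big|\sum_{a\in\mathcal C}(\lambda_a-\bar\lambda)(S_a-S_1)\Big|\le H\varrho .$$

In the sum on the left, each unordered pair inside $\mathcal C$ contributes exactly $1$. The terms with $b\notin\mathcal C$ contribute at most $|\mathcal C|\cdot r\cdot2\varrho/(8r\varrho)=|\mathcal C|/4$ in modulus. Since $|\mathcal C|\ge2$, the sum has modulus at least $\frac12$. Thus $\varrho\ge1/H$, and so $\epsilon\ge1/H$.

**Step 5. Approximate projectors.** The discriminant of $X(z)$ equals $\det(\operatorname{tr}X^{a+b})_{0\le a,b<r}$, and $(\operatorname{tr}X^k)'=k\operatorname{tr}(X^{k-1}\nabla X)$. By (10), the discriminant changes by at most $H2^{-N}$ on $|z|\le\frac12$. So the eigenvalues of $X(z)$ stay at least $1/H$ apart there.

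Let $P_j(z)$ be the spectral projectors of $X(z)$. The Riesz formula, together with

$$\nabla(\zeta-X)^{-1}=(\zeta-X)^{-1}(\nabla X)(\zeta-X)^{-1},$$

gives

$$\|P_j\|\le H,\qquad\|\nabla P_j\|\le H2^{-N}.$$

The $j$-th eigenvalue has derivative $\operatorname{tr}(P_j\nabla X)$, so it stays within $H2^{-N}$ of its value at $0$. This identifies the eigenvalues consistently, and each $P_j(z)$ can be evaluated in polynomial time.

**Step 6. The matrices $U$ and $\Phi$.** On $|z|\le\frac14$, approximate each diagonal entry $f_{j\nu}$ of $P_j$ within $1/(8r)$ by a polynomial $\tilde f_{j\nu}$ of degree $O(\log H)$. Partition $I$ by Lemma 5, using the zeros of the nonzero $\tilde f_{j\nu}$, with $\theta=c/\log H$ and $\delta=1/H$.

Let $J$ be a piece with centre $z_J$. For each $j$, choose $\nu$ maximizing $|\tilde f_{j\nu}(z_J)|$. This maximum is at least $7/(8r)$, because $\operatorname{tr}P_j=1$. It follows that $|f_{j\nu}|\ge1/(4r)$ on $D(z_J,2|J|)$. For $|J|>\delta$ this comes from Lemma 4(i), and for $|J|\le\delta$ from Cauchy's estimate.

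On this disc put

$$u_j=P_je_\nu/f_{j\nu},\qquad v_j=e_\nu^{\mathsf T}P_j,\qquad\phi_j=\int_{z_J}^zv_j(Au_j-u_j') .$$

Then $v_iu_j=\delta_{ij}$ and $u_jv_j=P_j$. Differentiating $u_j=P_ju_j$ gives

$$u_j'+\phi_j'u_j-Au_j=(\nabla P_j)u_j .$$

Let $U=(u_1,\dots,u_r)$ and $\Phi=\operatorname{diag}(\phi_j)$. Then $U,U^{-1},U',\Phi'$ are bounded by $H$, and

$$\|(U'+U\Phi')U^{-1}-A\|\le H2^{-N}.$$

The left side is the residual of $Ue^\Phi$, and it contains no exponential. The bound therefore persists on $J$ when $U$ and $\Phi$ are replaced by polynomials that approximate them, with their first derivatives, within $2^{-N}$. These polynomials can be computed in polynomial time by §2. Undoing the rescaling completes the proof. ∎

## 6. Proof of Theorem 3

### 6.1 From residuals to errors

Condition (13) below plays the role of Olver's progressive-path condition [12].

**Proposition 8.** *Let $A$ be as in Theorem 2, and let $y\neq0$ solve (1). Suppose that a positive continuous function $g$, with $g(0)=|y(0)|$, satisfies*

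$$\|T(t,\tau)\|\,g(\tau)\le\kappa\,g(t)\qquad(0\le\tau\le t\le1). \tag{13}$$

*Given $\kappa\ge1$, and $y(0)$ with relative error $2^{-p}/(8\kappa^2)$, one can compute $y(1)$ with error $2^{-p}g(1)$. The time is polynomial in the input length, $p$ and $\log\kappa$.*

*Proof.* Put $\epsilon=2^{-p}/(8\kappa^2)$, and apply Theorem 2 with residual $\epsilon$. Across each $J=[a,b]$, propagate in floating point by

$$U_J(b)\,e^{\Phi_J(b)-\Phi_J(a)}\,U_J(a)^{-1}.$$

Apply the last factor exactly and the diagonal factor with small relative error. The matrix $U_J(b)$ has polynomial bit length, so its condition number has polynomial logarithm. Polynomial working precision thus makes the relative errors of all the steps sum to at most $\epsilon$.

The computed trajectory $\hat y$ satisfies $|\hat y'-A\hat y|\le\epsilon|\hat y|$, apart from jumps whose relative sizes sum to at most $\epsilon$. Put $S=\sup|\hat y|/g$. Duhamel's formula and (13) give

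$$|\hat y-y|\le\kappa\epsilon(1+2S)g .$$

Since $|y|\le\kappa g$, we obtain $S\le2\kappa$. Hence $|\hat y-y|\le5\kappa^2\epsilon g$. ∎

Taking $g$ constant and $\kappa=1$ proves Theorem 3(iv). For the other parts we take $g=|y|$ and use the following criterion.

**Lemma 9.** *Let $r=2$ and $G(t)=|y(t)|^2/|\det T(t,0)|$. If $G(\tau)\le\kappa_0G(t)$ for all $\tau\le t$, then (13) holds with $g=|y|$ and $\kappa=1+\kappa_0\big(1+2\int_0^1\|A\|\big)$.*

*Proof.* Write any solution as $\xi=ay+\xi^\perp$ with $\xi^\perp\perp y$, and put $b=|\xi^\perp|/|y|$. Then $b=|\det(y,\xi)|/|y|^2$ is a constant multiple of $1/G$. So $b(t)\le\kappa_0b(\tau)$.

Also $a'=y^*(A+A^*)\xi^\perp/|y|^2$, so $|a'|\le2\|A\|b$. Together these give $|\xi(t)|/|y(t)|\le\kappa|\xi(\tau)|/|y(\tau)|$. ∎

Call a quantity *moderate* if it is at most $2^{s^{O(1)}}$, with an effective bound. We have shown that a solution can be continued along a segment with relative accuracy, provided $G$ never drops by more than a moderate factor.

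### 6.2 Values of Jacobi polynomials

Take $y=(P,P')^{\mathsf T}$. By the Jacobi equation, up to a constant factor,

$$G=|1-z|^{\alpha+1}|1+z|^{\beta+1}\big(|P|^2+|P'|^2\big).$$

Choose a rational $\delta\in(0,\frac14)$, with $1/\delta$ moderate, such that successive terms of the hypergeometric series of $P$ and $P'$ at $\pm1$ have ratio at most $\frac14$ in modulus when $|z\mp1|\le2\delta$. In these two discs, $P$ and $P'$ have no zeros and can be computed directly with relative accuracy.

All zeros of $P$ and $P'$ lie in $(-1,1)$. So $G$ increases along vertical lines leaving the real axis. It also increases along the real axis moving outwards from $[-1,1]$.

If $|\operatorname{Re}z\mp1|\le\delta$, we reach $z$ vertically from one of the two discs. Otherwise we first reach $x=\operatorname{Re}z$ along the real axis and then move vertically. The only case left is to reach a real $x$ with $|x|\le1-\delta$.

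Put $x=\tanh\tau$ and $u=(1-x)^{\alpha/2}(1+x)^{\beta/2}P$, and let dots denote $d/d\tau$. Then $\ddot u=Wu$, where

$$W=\tfrac12\alpha^2(1+x)+\tfrac12\beta^2(1-x)-l(l+1)(1-x^2),\qquad l=n+\tfrac12(\alpha+\beta)>0 .$$

On $|x|\le1-\delta$, the functions $G$ and $u^2+\dot u^2$ agree up to moderate factors. The function $W$ is convex in $x$. Let $x_*$ minimize it on $[-1,1]$. By symmetry, assume the target is at least $x_*$, and travel to it leftwards from $1-\delta$. On this path $\dot W\ge0$. The path has at most two parts.

*Where $W>1$.* If this part is present, then $\alpha^2=W(1)>1$, so $\alpha>1$ and $u,\dot u\to0$ as $\tau\to\infty$. The derivative of $u\dot u$ is $\dot u^2+Wu^2>0$, so $u\dot u<0$. Hence $u^2+\dot u^2$, whose derivative is $2(1+W)u\dot u$, increases in the direction of travel.

*Where $W\le1$.* The energy $\mathcal E=\dot u^2+(2-W)u^2$ agrees with $u^2+\dot u^2$ up to a moderate factor, and

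$$\dot{\mathcal E}=4u\dot u-\dot Wu^2\le2\mathcal E .$$

The range of $\tau$ has length at most $\log(2/\delta)$. So in the direction of travel, $\mathcal E$ drops by at most the factor $(2/\delta)^2$.

Lemma 9 and Proposition 8 now give the first assertion of (i). The second follows from $|P'/P|\le n/\operatorname{dist}(z,[-1,1])$. ∎

### 6.3 Zeros, weights and eigenvalues

**Lemma 10.** *Let $F(z)=F(0)\prod_j(1-z/E_j)$, where $F(0)\neq0$ and $1\le E_1\le E_2\le\cdots$. Suppose $\sum_j1/E_j\le\Lambda$ and $E_k\le\Lambda$, with $\Lambda$ a known moderate number. If $F$ can be evaluated with relative accuracy in polynomial time at non-real points of $\mathbb Q(i)$, then $E_k$ can be computed in polynomial time.*

*Proof.* In the upper half-plane put $\psi(z)=\sum_j\log(1-z/E_j)$. Then $|\psi'(z)|\le\Lambda|z|/\operatorname{Im}z$. We can evaluate $\psi'$ from the quotient $(F(z+t)/F(z)-1)/t$, with $t$ exponentially small.

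Let $\epsilon=2^{-p-2}$, $\eta=\epsilon/(10\Lambda^2)$ and $0\le x\le\Lambda$. Note that $|\psi(i\eta)|\le\Lambda\eta$. The path $i\eta\to i\Lambda\to x+i\Lambda\to x+i\eta$ is covered by the halves of $O(\log(\Lambda/\eta))$ discs $D(z,\frac12\operatorname{Im}z)$. Integrating polynomial approximations to $\psi'$ along it, we compute

$$\nu(x)=-\frac1\pi\operatorname{Im}\psi(x+i\eta)=\frac1\pi\sum_j\operatorname{arccot}\frac{E_j-x}\eta$$

within $\frac14$. Here $\operatorname{arccot}$ takes values in $(0,\pi)$.

If $x\le E_k-\epsilon$, then $E_j/(E_j-x)\le\Lambda/\epsilon$ for $j\ge k$. So $\nu(x)\le k-1+\frac1{10}$.

If $x\ge E_k+\epsilon$, then $\nu(x)\ge k(1-\eta/\epsilon)\ge k-\frac1{10}$, because $k\le\Lambda^2$.

Comparing the computed value with $k-\frac12$ thus certifies either $E_k<x+\epsilon$ or $E_k>x-\epsilon$. Bisection finishes the proof. ∎

*Proof of (ii).* Apply Lemma 10 to $F(z)=P(z-2)$ with $\Lambda=n+3$. This gives the zero $x_k$. Its weight is

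$$\frac{2^{\alpha+\beta+1}\,\Gamma(n+\alpha+1)\,\Gamma(n+\beta+1)}{n!\;\Gamma(n+\alpha+\beta+1)\,(1-x_k^2)\,P'(x_k)^2}.$$

We have $|x_k\mp1|>2\delta$, and the coefficient matrix is moderate on $|x|\le1-\delta$. By Gronwall's inequality, at a sufficiently accurate approximation of $x_k$ the vector $(P,P')$ equals $(0,P'(x_k))$ up to a small relative error. Polynomially many digits suffice, so (i) gives the weight. ∎

*Proof of (iii).* After adding a constant, assume $0\le V\le M$ with $M$ moderate. Let $u''=(V-E)u$ with $u(0)=0$ and $u'(0)=1$, and put $F(E)=u(1)$.

The function $F$ is entire of order $\frac12$. Its zeros are the eigenvalues, and they satisfy $\pi^2j^2\le E_j\le\pi^2j^2+M$. By Hadamard's theorem, $F$ has the form required in Lemma 10, with $\Lambda=10k^2+M$. It remains to evaluate $F(E)$ for non-real $E$, which we now count as part of the input.

Here $G=|u|^2+|u'|^2$. Put $\ell=c/(1+M+|E|)$. On any interval of length $\ell$ in $[0,1]$ containing $\tau$, the function $u$ differs from its linear Taylor polynomial at $\tau$ by at most $C(M+|E|)\ell^2G(\tau)^{1/2}$. If $c$ is small, the integral of $|u|^2$ over that interval is therefore at least $c'\ell^3G(\tau)$, for an absolute constant $c'>0$.

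For $t\ge\max(\tau,\ell)$, Green's identity now gives

$$G(t)\ge|u(t)u'(t)|\ge|\operatorname{Im}E|\int_0^t|u|^2\ge c'\,|\operatorname{Im}E|\,\ell^3\,G(\tau).$$

For $\tau\le t\le\ell$, Gronwall's inequality gives $G(\tau)\le CG(t)$. So Lemma 9 applies with moderate $\kappa_0$, and we obtain the vector $(u(1),u'(1))$ with relative accuracy.

The displayed inequality with $\tau=t=1$ shows that $G(1)^{1/2}/|u(1)|$ is moderate. Hence $F(E)$ itself is obtained with relative accuracy. This completes the proof of Theorem 3. ∎
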